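\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[1-D symmetry in $\re^4$ for nonlocal equations of order one]
{Energy estimates and 1-D symmetry in dimension four for nonlocal equations of order one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Allen--Cahn equation $Lu=u-u^3$, where $L$ is any symmetric, translation invariant, uniformly elliptic integro-differential operator of order one. The kernel is only measurable, and it need not be radial or homogeneous.

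We prove that every monotone solution in $\re^4$ with $|u|\le1$ is one-dimensional, with no assumption on its limits at infinity. This is De Giorgi's conjecture in dimension four for the whole class. It was known for the half-Laplacian. The proof starts from the sharp energy estimate $CR^{3}\log R$ and uses it one dyadic scale at a time.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the symmetry of bounded solutions of
\begin{equation}\label{eq}
Lu=f(u)\quad\text{in }\re^n,\qquad Lu(x)=\mathrm{PV}\int_{\re^n}\{u(x)-u(y)\}K(x-y)\,dy,
\end{equation}
where $K$ is a measurable function such that
\begin{equation}\label{K}
K(z)=K(-z),\qquad \lambda|z|^{-n-1}\le K(z)\le\Lambda|z|^{-n-1}
\end{equation}
for some constants $0<\lambda\le\Lambda$. The class contains the half-Laplacian, the anisotropic kernels $\|z\|^{-n-1}$ given by arbitrary norms, and kernels whose anisotropy changes from one scale to another.

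For $-\Delta u=u-u^3$, De Giorgi asked whether a bounded solution which increases in one direction must depend on a single variable when $n\le8$. The answer is positive for $n=2$ \cite{GG} and $n=3$ \cite{AC}, and negative for $n\ge9$ \cite{dPKW}. Savin \cite{S1} treated $n\le8$ assuming that
\begin{equation}\label{limits}
\lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\quad\text{for all }x'\in\re^{n-1}.
\end{equation}
This assumption has recently been removed for $n=4$ in \cite{CFFFS,LLW}, and for $n\le8$ in the preprint \cite{OAI}. Anisotropy lowers the critical dimension. For anisotropic second order equations, Chen, Lan, and Liu \cite{CLL} prove symmetry in $\re^4$ under \eqref{limits}, while Lu, Wang, Wei, and Wu \cite{LWWW} construct a counterexample in $\re^5$.

For the half-Laplacian, the conjecture was proved by Cabr\'e and Sol\`a-Morales \cite{CSM} for $n=2$, and by Cabr\'e and Cinti \cite{CC1} for $n=3$. The latter authors extended their result to $(-\Delta)^s$, $1/2\le s<1$, in \cite{CC2}. Savin \cite{S2} reached $n\le8$ under \eqref{limits}, and Figalli and Serra \cite{FS} proved the full conjecture for the half-Laplacian in $\re^4$. These works rely on a local extension problem \cite{CS}, which is not available for a general kernel.

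For general kernels, the published proofs of the conjecture that we know of concern the plane; see \cite{HRSV,CSV,FaS}. Dipierro, Serra, and Valdinoci \cite{DSV} proved an improvement of flatness for a class of homogeneous anisotropic operators, but of order less than one.

Here we settle the conjecture in $\re^4$ for every kernel satisfying \eqref{K}. We take $f=-G'$, where $G\in C^2(\re)$ and
\begin{equation}\label{G}
\begin{gathered}
G\ge0=G(\pm1),\qquad G>0\ \text{ in }(-1,1),\qquad G''(\pm1)>0,\\
G''<0\ \text{ at every critical point of $G$ in }(-1,1).
\end{gathered}
\end{equation}
Examples are the Allen--Cahn potential $(1-u^2)^2/4$ and the Peierls--Nabarro potential $1+\cos\pi u$.

\begin{teo}\label{main}
Let $n=4$, and assume \eqref{K} and \eqref{G}. Let $u:\re^4\to[-1,1]$ be a solution of \eqref{eq} such that $\partial_{x_4}u>0$ in $\re^4$.

Then, $u$ is 1-D, that is, $u(x)=g(\omega\cdot x)$ for some unit vector $\omega$ and some function $g:\re\to\re$.
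\end{teo}

To state our other results, set
$$\cB(v,w)=\frac12\iint\{v(x)-v(y)\}\{w(x)-w(y)\}K(x-y)\,dx\,dy$$
and, for a ball $B$,
$$\cE(w,B)=\frac14\iint_{\re^{2n}\setminus(B^c\times B^c)}|w(x)-w(y)|^2K(x-y)\,dx\,dy+\int_BG(w)\,dx.$$

\begin{defin}
Let $u$ be a bounded solution of \eqref{eq}.
\begin{enumerate}
\item[a)] It is \emph{stable} if $\cB(\xi,\xi)\ge\int f'(u)\xi^2dx$ for every $\xi\in H^{1/2}(\re^n)$ with compact support.
\item[b)] It is a \emph{global minimizer} if $\cE(u,B)\le\cE(w,B)$ for every ball $B$ and every Lipschitz $w:\re^n\to[-1,1]$ equal to $u$ outside $B$.
\item[c)] Assuming \eqref{G}, we denote by $\cM$ the set of stable solutions $u:\re^4\to[-1,1]$ with $\partial_{x_4}u\ge0$.
\end{enumerate}
\end{defin}

The solutions in Theorem \ref{main} belong to $\cM$, and we will show that every element of $\cM$ is 1-D. To dispense with \eqref{limits}, we first extend to all kernels the classification of stable solutions in \cite{FS}.

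\begin{teo}\label{stable}
Let $n=3$, assume \eqref{K}, and let $f$ be any $C^1$ function. Then, every bounded stable solution of \eqref{eq} has the form $g(\omega\cdot x)$ with $g$ nondecreasing.
\end{teo}

From here we follow the strategy of Cabr\'e and Cinti \cite{CC1,CC2}. The classification in one dimension less makes a monotone solution a minimizer, and a comparison with a function which is constant in the bulk gives the sharp growth of the energy. For minimizers with rough kernels, energy bounds of this type appear in \cite{CP}.

\begin{teo}\label{energy}
Every $u\in\cM$ is a global minimizer. Moreover, for every ball $B_R$ of radius $R\ge2$,
\begin{equation}\label{en}
\cE(u,B_R)+\int_{B_R}(1-|u|)\,dx\le CR^3\log R
\end{equation}
and
\begin{equation}\label{bv}
\int_{B_R}|\nabla u|\,dx\le CR^3,
\end{equation}
where $C$ depends only on $\lambda$, $\Lambda$, and $G$.
\end{teo}

In \cite{CC1,CC2}, the energy estimate is inserted in a Liouville theorem which allows the growth $R^2\log R$. In $\re^4$, \eqref{en} exceeds this by a full power of $R$. We use instead that the logarithm counts the dyadic scales between $1$ and $R$, so that a typical scale carries an energy of order $R^3$. This observation gives \eqref{bv}. It also shows that blow-downs minimize an anisotropic perimeter obtained by averaging $K$ over scales, and a Bernstein theorem makes them flat.

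Flatness at each large scale does not prevent the interface from rotating slowly as the scale varies. The main new estimate rules this out.

\begin{teo}\label{tilt}
Let $u\in\cM$ be nonconstant. Then, there is a unit vector $\omega$ such that, for every ball $B_R$ of radius $R\ge2$,
\begin{equation}\label{tilt-est}
\int_{B_R}\{|\nabla u|-\omega\cdot\nabla u\}\,dx\le CR^{3-\beta},\qquad\beta=1/168.
\end{equation}
\end{teo}

The proof is a De Giorgi iteration on the tilt of the level sets, a device used by Bellettini \cite{Be} for stable minimal hypersurfaces. In our setting the stability inequality loses a factor $\log R$. We recover it by choosing a good dyadic scale $r$ and applying the Michael--Simon inequality on the zero set of $u$ mollified at scale $r$. Theorem \ref{main} then follows by the sliding method.

\begin{oss}
We do not treat operators of other orders, and we do not know whether Theorem \ref{main} fails in $\re^5$ for some kernel satisfying \eqref{K}. The example in \cite{LWWW} suggests that it does.
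\end{oss}

\begin{oss}\label{reg}
We use the following standard facts. By the interior estimates in \cite[Chapter 2]{FR}, a bounded weak solution of \eqref{eq} belongs to $C^{1,\alpha}(\re^n)$ for some $\alpha>0$, with a bound depending only on $n$, $\lambda$, $\Lambda$, $f$, and $\|u\|_{L^\infty}$. Hence the equation holds pointwise. Moreover, $\cM$ is translation invariant and compact under local uniform convergence.

The Caccioppoli inequality for difference quotients shows that $\nabla u\in H^{1/2}_{\rm loc}$ and that
\begin{equation}\label{lin}
\cB(\partial_eu,\xi)=\int f'(u)\,\partial_eu\,\xi\,dx
\end{equation}
for every direction $e$ and every bounded $\xi\in H^{1/2}$ with compact support. If $\partial_eu>0$, we may use $\xi^2/\partial_eu$ as a test function. Since $(a-b)(p^2/a-q^2/b)\le(p-q)^2$ for $a,b>0$, it follows that $u$ is stable.
\end{oss}

The remaining sections are arranged as follows:
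\begin{itemize}
\item Section 2 contains two inequalities for stable solutions.
\item Sections 3 and 4 contain the proofs of Theorems \ref{stable} and \ref{energy}.
\item In section 5 we identify the blow-down limits, and in section 6 we show that they are flat.
\item Section 7 is devoted to Theorem \ref{tilt}.
\item Section 8 completes the proof of Theorem \ref{main}.
\end{itemize}

\section{Two inequalities for stable solutions}

In this section $n\ge2$, $f\in C^1$, and $u$ is a bounded stable solution. Constants may depend on $n$, $\lambda$, $\Lambda$, and $\|u\|_{C^1}$. We write
$$d\mu=|\nabla u|\,dx,\qquad\nu=\nabla u/|\nabla u|,\qquad dk=K(x-y)\,d\mu(x)\,d\mu(y).$$
The value of $\nu$ where $\nabla u=0$ is irrelevant.

For $b=0$, the next result is a nonlocal version of the inequality of Sternberg and Zumbrun \cite{SZ}; compare with \cite{FaS}.

\begin{prop}\label{SZ}
Let $b\in\re^n$ and $\phi=(1-b\cdot\nu)_+$. Then, for every Lipschitz function $\eta$ with compact support,
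\begin{equation}\label{sz}
\iint\phi(x)\eta(x)^2|\nu(x)-\nu(y)|^2\,dk\le\iint\phi(x)\phi(y)|\eta(x)-\eta(y)|^2\,dk.
\end{equation}
\end{prop}

\begin{proof}
Set $F=(|\nabla u|-b\cdot\nabla u)_+$ and $Y=F(\nu-b)$. Both are Lipschitz functions of $\nabla u$, and $Y\cdot\nabla u=F^2$. By \eqref{lin} and stability,
\begin{align*}
\sum_i\cB(\partial_iu,\eta^2Y_i)&=\int f'(u)\eta^2F^2dx\le\cB(\eta F,\eta F)\\
&=\cB(F,\eta^2F)+\frac12\iint F(x)F(y)|\eta(x)-\eta(y)|^2K(x-y)\,dx\,dy.
\end{align*}
The integrand of $\sum_i\cB(\partial_iu,\eta^2Y_i)-\cB(F,\eta^2F)$ is $\frac12\{h(x,y)+h(y,x)\}K(x-y)$, where
$$h(x,y)=\eta(x)^2\{F(x)F(y)-Y(x)\cdot\nabla u(y)\}.$$
Since $F(y)\ge|\nabla u(y)|-b\cdot\nabla u(y)$, we have
$$h(x,y)\ge\tfrac12\eta(x)^2F(x)|\nabla u(y)|\,|\nu(x)-\nu(y)|^2.$$
This gives \eqref{sz}.
\end{proof}

For $R\ge2$, define
$$M(R)=1+\sup_{x\in\re^n,\ 0<r\le R}\frac{\mu(B_r(x))}{r^{n-1}},\qquad
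N(R)=\sup_{x_0\in\re^n}\iint_{B_R(x_0)\times\re^n}|\nu(x)-\nu(y)|^2dk.$$
We have $\mu(B_r(x))\le Cr^n$ for all $r$. By covering, $\mu(B_r(x))\le CM(R)r^n/R$ for $r\ge R$. Splitting into dyadic shells, we obtain
\begin{equation}\label{shell}
\int\log^2\Big(1+\frac{|x-y|}R\Big)K(x-y)\,d\mu(y)\le C\,\frac{M(R)\log R}{R^2}\quad\text{for all }x.
\end{equation}
Indeed, $\{|x-y|<1\}$ contributes at most $CR^{-2}$. Each shell between $1$ and $R$ contributes at most $CM(R)R^{-2}$, and so do all the larger shells together. Now use \eqref{sz} with $b=0$ and a standard cutoff between $B_R(x_0)$ and $B_{2R}(x_0)$. We get
\begin{equation}\label{N}
N(R)\le CR^{n-3}M(R)^2\log R.
\end{equation}

Fix a smooth, radially nonincreasing mollifier $\varphi$ supported in $\overline B_1$. Set $\varphi_r=r^{-n}\varphi(\cdot/r)$ and
$$v_r=u*\varphi_r.$$
The second inequality says that mollification cancels little of the gradient when $N$ is small. The idea of deriving $BV$ bounds from stability comes from \cite{CSV}.

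\begin{lem}\label{moll}
Let $R\ge2$, $0<r\le R$, and $|e|=1$. Let $S$ be a measurable subset of a ball of radius $R$, and let $S_r$ be its $r$-neighborhood. Then,
\begin{equation}\label{cancel}
\int_S|\partial_eu|\,dx\le\int_{S_r}|\partial_ev_r|\,dx+C\{R^nrN(R)\}^{1/2}.
\end{equation}
As a consequence, for all $\delta\in(0,1]$ and all balls $B_R$,
\begin{equation}\label{delta}
R^{1-n}\mu(B_R)\le C/\delta+C\{\delta R^{3-n}N(R)\}^{1/2},
\end{equation}
and
\begin{equation}\label{Mlog}
M(R)\le C\log R.
\end{equation}
\end{lem}

\begin{proof}
Since $|pq|-pq\le\frac12(p-q)^2$ for real $p$ and $q$, we have $(|\partial_eu|*\varphi_r)^2-(\partial_ev_r)^2\le\Theta^2$, where
$$\Theta(x)^2=\iint\varphi_r(x-y)\varphi_r(x-y')|\nu(y)-\nu(y')|^2d\mu(y)\,d\mu(y').$$
Here $|y-y'|\le2r$, and thus $K(y-y')\ge cr^{-n-1}$. It follows that $\int_{S_r}\Theta^2\le CrN(R)$. We integrate $|\partial_eu|*\varphi_r\le|\partial_ev_r|+\Theta$ over $S_r$ and use the Cauchy--Schwarz inequality. This proves \eqref{cancel}.

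Taking $r=\delta R$ and using $|\nabla v_r|\le C/r$ gives \eqref{delta}. We apply \eqref{delta} and \eqref{N} to all radii between $2$ and $R$, and find
$$M(R)\le C/\delta+C(\delta\log R)^{1/2}M(R).$$
The choice $\delta=c/\log R$, with $c$ small, yields \eqref{Mlog}.
\end{proof}

\section{Stable solutions in $\re^3$}

As in \cite{FS}, we remove the logarithm in \eqref{Mlog} by spreading the cutoff over many scales.

\begin{proof}[Proof of Theorem \ref{stable}]
Let $2\le\rho<\rho'$ and $A=\log(\log\rho'/\log\rho)$. Consider
$$\eta(x)=\Big(1-\frac1A\log\frac{\log\max\{|x|,\rho\}}{\log\rho}\Big)_+,$$
which equals $1$ in $B_\rho$ and vanishes outside $B_{\rho'}$. If $|x|\le|y|$ and $R=\max\{|x|,\rho\}$, then
$$|\eta(x)-\eta(y)|\le\frac{\log(1+|x-y|/R)}{A\log R},$$
and the left-hand side is zero if $|x|\ge\rho'$. We use \eqref{sz} with $b=0$ and \eqref{shell}, and split $B_{\rho'}$ dyadically. Since $n=3$ and the center is arbitrary,
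\begin{equation}\label{cap}
N(\rho)\le\frac{CM(\rho')^2}{A^2}\sum_{j\ge0,\ 2^j\rho\le\rho'}\frac1{\log(2^j\rho)}\le CM(\rho')^2\,\frac{1+A}{A^2}.
\end{equation}

The choice $\rho'=\rho^2$ gives $N(\rho)\le CM(\rho^2)^2$. Inserting this in \eqref{delta}, with $\delta$ small and fixed, we obtain
$$M(R)\le C+\tfrac14M(R^2).$$
After $j$ iterations, \eqref{Mlog} gives $M(R)\le C+C2^{-j}\log R$. Hence $M$ is bounded.

Letting $\rho'\to\infty$ in \eqref{cap}, we find $N(\rho)=0$ for all $\rho$. Therefore $\nabla u=|\nabla u|\,\omega$ for a fixed unit vector $\omega$, which is the assertion.
\end{proof}

\section{Energy estimate for monotone solutions in $\re^4$}

From now on $n=4$ and \eqref{G} holds.

\begin{lem}\label{lim}
Let $u\in\cM$ and $u^\pm=\lim_{x_4\to\pm\infty}u$. Then, each of $u^\pm$ is either one of the constants $\pm1$, or has the form $g(\omega\cdot x)$ with $g$ nondecreasing and $g(\pm\infty)=\pm1$.

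In particular, if $u\not\equiv1$ then some sequence of translates of $u$ converges to $-1$ locally uniformly. The symmetric statement holds if $u\not\equiv-1$.
\end{lem}

\begin{proof}
The functions $u^\pm$ belong to $\cM$ and do not depend on $x_4$. Thus they solve \eqref{eq} in $\re^3$ for the kernel $\int K(z',t)\,dt$, which satisfies \eqref{K} with other constants. They are also stable in $\re^3$. To see this, test stability in $\re^4$ with $\xi(x')\chi(x_4/R)$, divide by $R$, and let $R\to\infty$.

By Theorem \ref{stable}, each has the form $g(\omega\cdot x)$ with $g$ nondecreasing. The limits $g(\pm\infty)$ are constant stable solutions. Testing with $\xi(x/R)$, we see that such a constant satisfies $G'=0$ and $G''\ge0$. By \eqref{G}, it equals $1$ or $-1$. The last assertion follows from $u^-\le u\le u^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
\textbf{Step 1: minimality.} We use a form of the calibration argument of \cite{AAC,CEF}. We may assume that $u$ is nonconstant. Let $w$ be a competitor in a ball $B$, and suppose first that $w\ge u$.

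Let $U\ge u$ be a solution with values in $[-1,1]$ which is nondecreasing in a direction $e$. For $t\ge0$, set $U_t=U(\cdot+te)$ and $w_t=\min\{w,U_t\}$. We claim that $\cE(w_t,B)$ is nondecreasing in $t$.

For $t<t'$, the function $\psi=w_{t'}-w_t$ vanishes outside $B$ and satisfies $0\le\psi\le C(t'-t)$. Moreover, $w_t=U_t$ wherever $\psi>0$. Thus $\psi$ and $U_t-w_t$ are nonnegative and have zero product, so that $\cB(U_t-w_t,\psi)\le0$. Consequently $\cB(w_t,\psi)\ge\cB(U_t,\psi)=\int f(w_t)\psi$, and
$$\cE(w_{t'},B)-\cE(w_t,B)\ge\int_B\{G(w_t+\psi)-G(w_t)+f(w_t)\psi\}\,dx\ge-C|B|(t'-t)^2.$$
Summing over finer and finer partitions proves the claim.

The $w_t$ are uniformly Lipschitz, so we may let $t\to\infty$ by dominated convergence. With $U=u$ and $e=e_4$ we get $\cE(u,B)\le\cE(\min\{w,u^+\},B)$. If $u^+\not\equiv1$, Lemma \ref{lim} allows us to repeat the argument with $U=u^+$. In both cases, $\cE(u,B)\le\cE(w,B)$.

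The case $w\le u$ is symmetric. The general case follows from
$$\cE(\max\{u,w\},B)+\cE(\min\{u,w\},B)\le\cE(u,B)+\cE(w,B).$$

\textbf{Step 2: proof of \eqref{en}.} We center $B_R$ at the origin and compare $u$ with $w=\eta+(1-\eta)u$, where $\eta=\min\{1,(R-|x|)_+\}$. This function equals $1$ in $B_{R-1}$, and $|w(x)-w(y)|\le C\min\{1,|x-y|\}$. Hence
$$\cE(u,B_R)\le\cE(w,B_R)\le CR^3+C\int_{B_R}\frac{dx}{1+R-|x|}\le CR^3\log R.$$

By \eqref{G}, $c(1-|t|)\le tf(t)+CG(t)$ on $[-1,1]$ for some $c>0$. Let now $\eta$ be a standard cutoff between $B_R$ and $B_{2R}$. Then
$$\int\eta uf(u)\,dx=\cB(u,\eta u)\le C\cE(u,B_{2R})+C\cB(\eta,\eta)\le CR^3\log R,$$
and \eqref{en} follows.

\textbf{Step 3: proof of \eqref{bv}.} We may take $R$ large. By considering the cases of equal and opposite signs, one checks that
\begin{equation}\label{pq}
|p-q|\le\tfrac12|p-q|^2+(1-|p|)+(1-|q|)\quad\text{for }p,q\in[-1,1].
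\end{equation}
Since $|\nabla v_r(x)|\le Cr^{-5}\int_{B_r}|u(x+z)-u(x)|\,dz$, for $r\le R$ we obtain
$$\int_{B_{2R}}|\nabla v_r|\,dx\le Cr^{-5}\int_{B_{2R}}\int_{B_r}|u(x+z)-u(x)|^2dz\,dx+\frac CrR^3\log R.$$
The sum of the first term over all dyadic $r$ is at most $C\cE(u,B_{2R})\le CR^3\log R$. Thus this term is at most $CR^3$ for some $r\in[R^{1/3},R^{2/3}]$. By \eqref{N} and \eqref{Mlog}, the last term in \eqref{cancel} is at most $CR^{17/6}(\log R)^{3/2}$ for such $r$. Now \eqref{cancel} gives \eqref{bv}.
\end{proof}

It follows that, uniformly for $u\in\cM$,
\begin{equation}\label{MN}
M(R)\le C\quad\text{and}\quad N(R)\le CR\log R.
\end{equation}

\section{Blow-down limits}

We consider integrands of the form
\begin{equation}\label{Phi}
\Phi(p)=\int_{S^3}|p\cdot\theta|\,a(\theta)\,d\theta,\qquad\lambda\le a\le\Lambda.
\end{equation}
They are even and 1-homogeneous. With $c_0=\int_{S^3}|\theta_1|\,d\theta$,
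\begin{equation}\label{ell}
\Phi(p)-c_0\lambda|p|\quad\text{and}\quad c_0\Lambda|p|-\Phi(p)\quad\text{are convex}.
\end{equation}
Hence $\Phi$ is $C^{1,1}$ away from the origin and uniformly elliptic. A set $E\subset\re^4$ of locally finite perimeter is a \emph{$\Phi$-minimizer} if it minimizes $P(E)=\int\Phi(D\chi_E)$ under compactly supported modifications.

The next result is of $\Gamma$-convergence type; compare with \cite{ABS,GM,SV}. The integrand may depend on the sequence of scales.

\begin{prop}\label{blow}
Let $u_j\in\cM$, $R_j\to\infty$, and $U_j(x)=u_j(R_jx)$. Then, along a subsequence, $U_j\to U=\chi_E-\chi_{E^c}$ in $L^1_{\rm loc}$, where $E$ is a $\Phi$-minimizer for some $\Phi$ as in \eqref{Phi}, and $E+te_4\subset E$ for all $t>0$.

Moreover, for all but countably many $\rho$,
\begin{equation}\label{strict}
\int_{B_\rho}\Phi(\nabla U_j)\,dx\to\int_{B_\rho}\Phi(DU).
\end{equation}
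\end{prop}

\begin{proof}
The convergence and the monotonicity follow from Theorem \ref{energy} and compactness in $BV$. Set $\ell_j=\log R_j$ and $K_j(z)=R_j^5K(R_jz)$. The function $U_j$ minimizes the energy with kernel $K_j$ and potential $R_jG$. Define
$$\Phi_j(p)=\frac1{\ell_j}\int_{1/R_j<|z|<1}|p\cdot z|\,K_j(z)\,dz.$$
In polar coordinates, $\Phi_j$ has the form \eqref{Phi}. We may therefore assume that $\Phi_j\to\Phi$ locally uniformly, with $\Phi$ as in \eqref{Phi}. We also assume that $|\nabla U_j|\,dx$ converges weakly to a measure $\sigma$. Finally, let
$$I_j(w,\rho)=\frac1{2\ell_j}\int_{B_\rho}\int_{\re^4}|w(x+z)-w(x)|^2K_j(z)\,dz\,dx.$$

\textbf{Step 1: upper bound.} Suppose that $|w_j|\le1$, $|\nabla w_j|\le CR_j$, and that $w_j$ is bounded in $BV_{\rm loc}$. Then, for $\rho<\rho'<\rho+1$,
\begin{equation}\label{up}
I_j(w_j,\rho)\le\int_{B_{\rho'}}\Phi(\nabla w_j)\,dx+o(1).
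\end{equation}
Indeed, for $|z|<\rho'-\rho$ we have
$$\int_{B_\rho}|w_j(x+z)-w_j(x)|^2dx\le\min\{2,CR_j|z|\}\int_{B_{\rho'}}|z\cdot\nabla w_j|\,dx.$$
The ranges $|z|<1/R_j$ and $|z|>\rho'-\rho$ contribute $O(1/\ell_j)$.

\textbf{Step 2: lower bound.} We claim that, for $\rho<\rho'$,
\begin{equation}\label{low}
I_j(U_j,\rho')\ge\int_{B_\rho}\Phi(\nabla U_j)\,dx-o(1).
\end{equation}
Fix $\eps\in(0,1/4)$, and let $r=R_j^{-\eps}$ and $V_j=U_j*\varphi_r$. Uniformly for $R_j^{\eps-1}<|z|<R_j^{-2\eps}$,
\begin{align*}
\frac12\int_{B_{\rho'}}|U_j(x+z)-U_j(x)|^2dx
&\ge\int_{B_{\rho'}}|U_j(x+z)-U_j(x)|\,dx-o(|z|)\\
&\ge\int_{B_{\rho'-r}}|z\cdot\nabla V_j|\,dx-o(|z|)\\
&\ge\int_{B_\rho}|z\cdot\nabla U_j|\,dx-o(|z|).
\end{align*}
The first inequality uses \eqref{pq} and \eqref{en}. The second holds because mollification does not increase $L^1$ norms and $D^2V_j$ is $O(1/r)$ in $L^1_{\rm loc}$. The third is \eqref{cancel} after rescaling, together with \eqref{MN}.

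We integrate against $K_j(z)/\ell_j$. The values of $z$ that we have left out contribute at most $C\eps|p|$ to $\Phi_j(p)$. Since $\eps$ is arbitrary, \eqref{low} follows.

\textbf{Step 3: comparison.} Let $\sigma(\partial B_\rho)=0$, and let $E'$ have locally finite perimeter and agree with $E$ outside a compact subset of $B_\rho$. Set $U'=\chi_{E'}-\chi_{(E')^c}$ and $W_j=U'*\varphi_{1/R_j}$. Then $W_j-U'$ is $O(1/R_j)$ in $L^1_{\rm loc}$, and hence $R_jG(W_j)$ is bounded in $L^1_{\rm loc}$.

Fix $\delta\in(0,1)$. Since $W_j-U_j\to0$ in $L^1(B_{\rho+\delta}\setminus B_\rho)$, this annulus contains a spherical shell $T_j$ of width $1/R_j$ such that $R_j\int_{T_j}|W_j-U_j|\to0$. Let $w_j$ equal $W_j$ inside the shell and $U_j$ outside it, with a linear radial cutoff across $T_j$.

The potential energy of $w_j$ in the region where $U_j$ has been modified is bounded. So is the interaction between this region and the complement of $B_{\rho+2\delta}$. Minimality therefore gives
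$$I_j(U_j,\rho+2\delta)\le I_j(w_j,\rho+2\delta)+o(1).$$
By \eqref{low}, \eqref{up}, and the convexity of $\Phi$,
$$\int_{B_\rho}\Phi(\nabla U_j)\,dx\le\int_{B_{\rho+4\delta}}\Phi(DU')+C\int_{B_{\rho+3\delta}\setminus B_\rho}|\nabla U_j|\,dx+o(1).$$
We let $j\to\infty$ and then $\delta\to0$. Using lower semicontinuity, we get
$$\int_{B_\rho}\Phi(DU)\le\liminf_j\int_{B_\rho}\Phi(\nabla U_j)\,dx\le\limsup_j\int_{B_\rho}\Phi(\nabla U_j)\,dx\le\int_{B_\rho}\Phi(DU').$$
Thus $E$ is a $\Phi$-minimizer, and the choice $E'=E$ gives \eqref{strict}.
\end{proof}

\section{A Bernstein type theorem}

Fix $\Phi$ as in \eqref{Phi}. We normalize $\Phi$-minimizers to be open, with $\partial E$ equal to the support of $D\chi_E$. A point of $\partial E$ is \emph{regular} if $\partial E$ is a $C^1$ hypersurface near it, and \emph{singular} otherwise. We need the regularity theory of Schoen, Simon, and Almgren \cite{SSA}, as extended by Figalli \cite{F} to uniformly elliptic $C^{1,1}$ integrands.

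\begin{teo}[\cite{SSA,F}]\label{known}
The following hold for $\Phi$-minimizers in $\re^4$.
\begin{enumerate}
\item[a)] Every sequence $E_j$ of them has a subsequence converging in $L^1_{\rm loc}$ to a $\Phi$-minimizer, and the boundaries converge locally in the Hausdorff sense.
\item[b)] Suppose that the limit agrees in $B_2$ with a half-space whose boundary contains $0$. Then, for large $j$, $\partial E_j\cap B_1$ is a $C^{1,\alpha}$ graph, with $\alpha>0$ and the norm controlled independently of $j$.
\item[c)] The singular set is closed and has zero $\cH^1$ measure.
\end{enumerate}
\end{teo}

We begin with a maximum principle in the spirit of \cite{SW}.

\begin{lem}\label{half}
Let $E$ be a $\Phi$-minimizer contained in $\Pi=\{x_1>0\}$, with $0\in\partial E$. Then, $E=\Pi$ near $0$.
\end{lem}

\begin{proof}
We first show that $\partial\Pi\subset\partial E$. Write $x=(x_1,\bar x)$, and suppose that $(0,\bar y)\notin\partial E$. Then $E$ does not meet $\{x_1<\delta,\ |\bar x-\bar y|<2\delta\}$ for some $0<\delta<|\bar y|$. Let $\gamma$ be smooth in $\re^3$, with
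$$\gamma(\bar x)=|\bar x-\bar y|^{-q}-(2|\bar y|)^{-q}\quad\text{for }|\bar x-\bar y|\ge\delta.$$
Set $h=x_1-\eps\gamma(\bar x)$ and $X=\nabla\Phi(\nabla h)$. The field $X$ is Lipschitz. By \eqref{ell}, if $q$ is large and then $\eps$ is small, we have $\operatorname{div}X<0$ a.e.\ in $\{|\bar x-\bar y|>\delta\}$. This is the usual computation for Hopf's barrier; it can be carried out for smooth weights $a$ and then passed to the limit.

For small $\eps$, the set $S=E\cap\{h<0\}$ is bounded and lies in that region. It has positive measure, since $h(0)<0$. We choose $\eps$ so that $\cH^3(\partial E\cap\{h=0\})=0$. Recall that $X\cdot p\le\Phi(p)$, with equality for $p=\nabla h$. Computing perimeters in a large ball, the divergence theorem gives
$$0>\int_S\operatorname{div}X\,dx\ge P(E\setminus S)-P(E)\ge0,$$
a contradiction.

Thus $\partial\Pi\subset\partial E$. By Theorem \ref{known} c), $E=\Pi$ near $\cH^3$-almost every point of $\partial\Pi$. Hence $D=\Pi\setminus E$ satisfies $P(E)=P(\Pi)+P(D)$ in every ball. For any competitor $D'$ of $D$ we have $P(E)\le P(\Pi\setminus D')\le P(\Pi)+P(D')$. So $D$ is a $\Phi$-minimizer contained in $\Pi$, and $\partial\Pi\not\subset\partial D$. By the first part, $0\notin\partial D$, that is, $D$ is empty near $0$.
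\end{proof}

For entire graphs and smooth integrands, the next result is due to Simon \cite{Si}. We give a proof because we must allow vertical pieces and $C^{1,1}$ integrands.

\begin{prop}\label{bern}
Let $E\subset\re^4$ be a $\Phi$-minimizer such that $\partial E\neq\emptyset$ and $E+te_4\subset E$ for all $t>0$. Then, $E$ is a half-space.
\end{prop}

\begin{proof}
We call $e_4$ the vertical direction. By monotonicity, each vertical line meets $\partial E$ in a closed interval, possibly empty.

\textbf{Step 1.} \emph{If $e_4$ is tangent to $\partial E$ at a regular point $p$, then the vertical line through $p$ lies in $\partial E$ and consists of regular points.}

Near $p$, write $\partial E$ as the graph of a $C^1$ function $w$ over its tangent plane. The differences $w(\cdot+te_4)-w$ have a sign, and they solve uniformly elliptic linear equations in divergence form. We apply the Harnack inequality, divide by $t$, and let $t\to0$. This gives $\partial_{x_4}w\equiv0$ near $p$. Hence $E=D\times\re$ near $p$, for a $C^1$ domain $D\subset\re^3$.

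Let $p'\in\partial E$ be another point of the line. Near $p'$, monotonicity gives $E\supset D\times\re$ if $p'$ is above $p$, and $E\subset D\times\re$ if it is below. Lemma \ref{half} applies to any blow-up of $E$ at $p'$, or to its complement. By Theorem \ref{known} b), $p'$ is regular. Since the segment from $p$ to $p'$ lies in $\partial E$, the vector $e_4$ is tangent at $p'$, and $E$ is again a cylinder near $p'$. Thus $\partial E$ meets the line in a set which is both open and closed in it.

\textbf{Step 2.} \emph{There are no singular points.}

By Theorem \ref{known} c), every vertical segment in $\partial E$ contains a regular point, to which Step 1 applies. Hence the vertical line through a singular point $x^0$ meets $\partial E$ only at $x^0$. It follows that the part of $\partial E$ over a small ball $B'\subset\re^3$, centered at the projection of $x^0$, is bounded. By Step 1, this part has no vertical segments, and no regular points where $e_4$ is tangent.

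So it is the graph of a continuous $BV$ function $w$, which is $C^1$ outside the projection $S'$ of the singular set. Since the singular set is $\cH^3$-null, $w\in W^{1,1}$. Moreover, $w$ solves the Euler--Lagrange equation of the strictly convex functional $\int\Phi(-\nabla w,1)$.

As $\cH^1(S')=0$, there is a smaller concentric ball $B''$ whose boundary avoids $S'$. Therefore, for some $C$ and all small $y$, the function $(w(\cdot+y)-w-C|y|)_+$ vanishes near $\partial B''$. We use it to test the difference of the equations for $w(\cdot+y)$ and $w$. By strict convexity, it vanishes in $B''$. Thus $w$ is Lipschitz in $B''$, and $C^{1,\alpha}$ by the De Giorgi--Nash theorem. Hence $x^0$ is regular, a contradiction.

\textbf{Step 3.} Let $0\in\partial E$. Any blow-down of $E$ satisfies the hypotheses of the proposition, so it is regular at $0$ by Step 2. By a diagonal argument, $E/R_j$ converges to a half-space for some $R_j\to\infty$. By Theorem \ref{known} b), $\partial E\cap B_{R_j}$ is a graph whose normal has $C^\alpha$ seminorm at most $CR_j^{-\alpha}$. Letting $j\to\infty$ concludes the proof.
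\end{proof}

We now return to equation \eqref{eq}.

\begin{cor}\label{flat}
Let $u_j\in\cM$ satisfy $\sup_j|u_j(0)|<1$, and let $R_j\to\infty$. Then, along a subsequence and for some unit vector $\omega$,
$$U_j(x)=u_j(R_jx)\to\operatorname{sign}(\omega\cdot x)$$
in $L^1_{\rm loc}$ and locally uniformly in $\{\omega\cdot x\ne0\}$. Moreover,
\begin{equation}\label{exc}
\int_{B_\rho}\{|\nabla U_j|-\omega\cdot\nabla U_j\}\,dx\to0\quad\text{for every }\rho.
\end{equation}
\end{cor}

\begin{proof}
By Propositions \ref{blow} and \ref{bern}, every blow-down limit is either constant or corresponds to a half-space. A half-space which occupies a small enough fraction of $B_1$ does not meet $B_{1/2}$. By compactness, there are $\delta\in(0,1)$ and $R_0$ with the following property. If $u\in\cM$, $R\ge R_0$, and the average of $1-u$ over $B_R(x)$ is at most $\delta$, then so is its average over $B_{R/2}(x)$.

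Let $U$ be the limit of $U_j$. Suppose that $U=1$ near a point $y$, and that $y_j\to y$. We claim that $U_j(y_j)\to1$. Otherwise, a subsequence of $u_j(R_jy_j+\cdot)$ converges to some $\tilde u\in\cM$ with $\tilde u\not\equiv1$. We iterate the property above, starting from a radius $2^mR_0$ comparable to a small multiple of $R_j$. We find that the average of $1-\tilde u$ over every ball of radius $R_0$ is at most $\delta$. This contradicts Lemma \ref{lim}.

The same argument applies where $U=-1$. Hence the convergence is locally uniform away from $\partial E$, and $0\in\partial E$. That is, $U=\operatorname{sign}(\omega\cdot x)$.

Finally, \eqref{ell} gives $c_0\lambda(|p|-\omega\cdot p)\le\Phi(p)-\nabla\Phi(\omega)\cdot p$. Together with \eqref{strict} and the weak convergence $\nabla U_j\rightharpoonup DU$, this proves \eqref{exc}.
\end{proof}

\section{Tilt estimate}

In this section $u\in\cM$ is nonconstant. By Lemma \ref{lim}, $Z=\{u=0\}$ is not empty. We work on the sets
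$$\Sigma_r=\{v_r=0\}.$$

Every point of $\Sigma_r$ is within distance $r$ of $Z$. Let $r$ be large and $z\in Z$. By Corollary \ref{flat}, $v_r(z+r\,\cdot)$ is $C^2$-close in $B_{10}$ to $\operatorname{sign}(\omega_z\cdot x)*\varphi$ for some unit vector $\omega_z$, uniformly in $z$. The latter function vanishes only on a hyperplane, where its gradient is not zero. Hence, for all large $r$, the set $\Sigma_r$ is a smooth properly embedded hypersurface, and
\begin{gather}
|\nabla v_r|\ge c/r\quad\text{on }\Sigma_r,\label{s1}\\
\cH^3(\Sigma_r\cap B_r(z))\ge cr^3\ \text{ for }z\in Z,\qquad\cH^3(\Sigma_r\cap B_{3r}(y))\le Cr^3\ \text{ for all }y.\label{s2}
\end{gather}
Since $\mu*\varphi_r\ge|\nabla v_r|$, we deduce from \eqref{s1} and \eqref{MN} that
\begin{equation}\label{s3}
cr^3\le\mu(B_r(x))\le\mu(B_{5r}(x))\le Cr^3\quad\text{for }x\in\Sigma_r.
\end{equation}

We will use the Michael--Simon inequality \cite{MS}. If $H$ is the mean curvature of $\Sigma_r$ and $g\ge0$ is Lipschitz with compact support, then
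\begin{equation}\label{ms}
\Big(\int_{\Sigma_r}g^{3/2}d\cH^3\Big)^{2/3}\le C\int_{\Sigma_r}\{|\nabla g|+|H|g\}\,d\cH^3,
\end{equation}
with a universal constant $C$.

Fix a unit vector $\omega$ and a point $x_0$. Balls $B_R$ with no center indicated are centered at $x_0$. Set
$$\tau=1-\omega\cdot\nu,\qquad\vartheta(t,R)=R^{-3}\mu(B_R\cap\{\tau>t\}).$$
The following lemma is the key step.

\begin{lem}\label{key}
There are constants $C$ and $R_1$, independent of $\omega$ and $x_0$, such that
\begin{equation}\label{step}
\vartheta(t+3h,R)\le Ch^{-3}\big\{\vartheta(t,4R)^{3/2}+R^{-1/7}\big\}
\end{equation}
for all $R\ge R_1$, $0\le t\le1/2$, and $0<h\le1$.
\end{lem}

\begin{proof}
Set $m=\mu(B_{4R}\cap\{\tau>t\})$ and $S=B_{3R}\cap\{\tau>t+h\}$.

\textbf{Step 1: choice of the scale.} We use \eqref{sz} with $b=\omega/(1-t)$ and a standard cutoff between $B_{3R}$ and $B_{4R}$. Here $\phi=(\tau-t)_+/(1-t)$ is at most $4$, is at least $h$ on $S$, and vanishes where $\tau\le t$. By \eqref{shell} and \eqref{MN},
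$$h\iint_{S\times\re^4}|\nu(y)-\nu(y')|^2\,dk\le CmR^{-2}\log R.$$
For each $r$, define
$$J_r=r^{-5}\iint_{\{y\in S,\ |y-y'|<5r\}}|\nu(y)-\nu(y')|^2d\mu(y)\,d\mu(y').$$
The sum of $J_r$ over all dyadic $r$ is at most a constant times the previous double integral. There are at least $c\log R$ dyadic scales in $[R^{1/3},R^{2/3}]$. We fix one of them for which
\begin{equation}\label{J}
J_r\le Ch^{-1}mR^{-2}.
\end{equation}

\textbf{Step 2: the Sobolev inequality.} Let $\zeta=\min\{1,(\tau-t-h)_+/h\}$. Take a smooth function $\chi$ with $0\le\chi\le1$, equal to $1$ in $B_1(0)$ and supported in $B_2(0)$. For $x$ near $\Sigma_r$, define
$$g(x)=\frac{\int\chi((x-y)/r)\,\zeta(y)\,d\mu(y)}{\int\chi((x-y)/r)\,d\mu(y)}.$$
Differentiating the quotient and using \eqref{s3}, we find on $\Sigma_r$ that
\begin{equation}\label{dg}
|\nabla g(x)|\le Cr^{-7}\iint_{B_{2r}(x)\times B_{2r}(x)}|\zeta(y)-\zeta(y')|\,d\mu(y)\,d\mu(y').
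\end{equation}

Next, let $e$ be a unit vector tangent to $\Sigma_r$ at $x$. Then $\int\varphi_r(x-y')\,e\cdot\nu(y')\,d\mu(y')=0$, while $\int\varphi_r(x-y')\,d\mu(y')\ge c/r$. Hence, for every $y$,
$$|e\cdot\nu(y)|\le Cr^{-3}\int_{B_r(x)}|\nu(y)-\nu(y')|\,d\mu(y').$$
Since $\nabla\partial_ev_r(x)=\int\nabla\varphi_r(x-y)\,e\cdot\nu(y)\,d\mu(y)$, \eqref{s1} gives
\begin{equation}\label{H}
|H(x)|\le Cr^{-7}\iint_{B_r(x)\times B_r(x)}|\nu(y)-\nu(y')|\,d\mu(y)\,d\mu(y').
\end{equation}

For $x\in\Sigma_r\cap B_{2R}$ we have $g(x)\le Cr^{-3}\mu(S\cap B_{2r}(x))$. We multiply this by \eqref{H}, and use the triangle inequality through $\nu(y'')$ with $y''\in S\cap B_{2r}(x)$. In \eqref{dg}, we use that $|\zeta(y)-\zeta(y')|\le|\nu(y)-\nu(y')|/h$, and that this difference vanishes unless $y$ or $y'$ belongs to $S$. Altogether,
$$|\nabla g(x)|+|H(x)|g(x)\le\frac C{hr^7}\iint_{(S\cap B_{2r}(x))\times B_{2r}(x)}|\nu(y)-\nu(y')|\,d\mu(y)\,d\mu(y').$$
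We integrate in $x$ using \eqref{s2}. Then we apply the Cauchy--Schwarz inequality, \eqref{MN}, and \eqref{J}:
$$\int_{\Sigma_r\cap B_{2R}}\{|\nabla g|+|H|g\}\,d\cH^3\le\frac C{hr^4}(r^3m)^{1/2}(r^5J_r)^{1/2}\le Ch^{-3/2}\frac mR.$$
We also have $\int_{\Sigma_r\cap B_{2R}}g\,d\cH^3\le Cm$. Applying \eqref{ms} to the product of $g$ and a cutoff between $B_{3R/2}$ and $B_{2R}$, we conclude that
\begin{equation}\label{level}
\cH^3\big(\Sigma_r\cap B_{3R/2}\cap\{g>1/2\}\big)\le Ch^{-9/4}(m/R)^{3/2}.
\end{equation}

\textbf{Step 3: conclusion.} We split $B_R\cap\{\tau>t+3h\}$ into three sets.

Let $Y_1$ consist of the points $y$ with $\operatorname{dist}(y,Z)\le2r$ such that $g>1/2$ on all of $\Sigma_r\cap B_{3r}(y)$. By \eqref{s2}, this piece of $\Sigma_r$ has area at least $cr^3$. Fubini's theorem, \eqref{s3}, and \eqref{level} give
$$\mu(Y_1)\le Ch^{-9/4}(m/R)^{3/2}\le Ch^{-3}R^3\vartheta(t,4R)^{3/2}.$$

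Let $Y_2$ consist of the remaining points with $\operatorname{dist}(y,Z)\le2r$. For $y\in Y_2$, there is $x\in\Sigma_r\cap B_{3r}(y)$ with $g(x)\le1/2$. By \eqref{s3}, the set of $y'\in B_{2r}(x)$ with $\tau(y')<t+2h$ has $\mu$-measure at least $cr^3$. Each such $y'$ satisfies $|y-y'|<5r$ and $|\nu(y)-\nu(y')|\ge h$. Since $Y_2\subset S$ and $m\le CR^3$,
$$\mu(Y_2)\le Ch^{-2}r^2J_r\le Ch^{-3}R^{3-2/3}.$$

Finally, let $Y_3$ consist of the points with $\operatorname{dist}(y,Z)>2r$. If $x$ is in the $r$-neighborhood of $Y_3$, then $u$ has a constant sign in $B_r(x)$. Hence $|\nabla v_r(x)|\le Cr^{-5}\int_{B_r(x)}(1-|u|)$. By \eqref{cancel}, \eqref{en}, and \eqref{MN},
$$\mu(Y_3)\le Cr^{-1}R^3\log R+C(R^5r\log R)^{1/2}\le CR^{3-1/7}.$$
The sum of the three bounds gives \eqref{step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tilt}]
We may assume that $u(0)=0$. Corollary \ref{flat}, with $u_j=u$, provides a sequence $R_j\to\infty$ and a unit vector $\omega$ for which \eqref{exc} holds. By \eqref{bv}, it suffices to prove \eqref{tilt-est} for $R$ larger than a fixed constant.

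Fix such an $R$ and any center $x_0$, and set $\eps=R^{-1/14}$. By \eqref{exc} and Chebyshev's inequality, there is an integer $\ell\ge1$ with $\vartheta(\eps,4^\ell R)\le\eps$. Indeed, it is enough to take $4^\ell R\in[R_j,4R_j)$ with $j$ large. For $0\le i\le\ell$, define
$$\rho_i=4^{\ell-i}R,\qquad\eps_i=2^{-i}\eps+\rho_i^{-1/14},\qquad h_i=\eps_i^{1/12},\qquad t_i=\eps+3\sum_{i'<i}h_{i'}.$$
Then $\eps_i\le2\eps$. Summing two geometric series, we get $t_\ell\le C\eps^{1/12}\le1/2$, with $C$ independent of $\ell$.

We claim that $\vartheta(t_i,\rho_i)\le\eps_i$ for all $i\le\ell$. This holds for $i=0$. If it holds for some $i<\ell$, we use \eqref{step} and $\rho_{i+1}^{-1/7}\le C\eps_i^2$ to obtain
$$\vartheta(t_{i+1},\rho_{i+1})\le C\eps_i^{-1/4}\{\eps_i^{3/2}+\eps_i^2\}\le\eps_i/2\le\eps_{i+1},$$
since $\eps$ is small. This proves the claim. Taking $i=\ell$ and recalling that $0\le\tau\le2$, we conclude that
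$$R^{-3}\int_{B_R}\tau\,d\mu\le Ct_\ell+2\vartheta(t_\ell,R)\le CR^{-1/168}.\qedhere$$
\end{proof}

\section{1-D symmetry in $\re^4$}

The last step is the sliding method of Berestycki, Caffarelli, and Nirenberg \cite{BCN}, which plays the same role in \cite{DSV}.

\begin{proof}[Proof of Theorem \ref{main}]
By Remark \ref{reg}, $u\in\cM$. Let $\omega$ be given by Theorem \ref{tilt}, and fix a unit vector $e$ with $e\cdot\omega>0$. We will prove that
$$w_t:=u(\cdot+te)-u\ge0\quad\text{for all }t>0.$$
By continuity, this gives $\partial_eu\ge0$ whenever $e\cdot\omega\ge0$. Hence $\partial_eu=0$ for $e\perp\omega$, and $u$ is 1-D.

\textbf{Step 1.} For every $\kappa\in(0,1)$ there is $T_\kappa$ such that
\begin{equation}\label{far}
|u(x)|\le1-\kappa\ \text{ and }\ t\ge T_\kappa\quad\Longrightarrow\quad\pm u(x\pm te)>1-\kappa/2.
\end{equation}
Otherwise, \eqref{far} fails for some points $x_j$ and some $t_j\to\infty$. We apply Corollary \ref{flat} to $u(x_j+\cdot)$ with $R_j=t_j$. Since \eqref{tilt-est} holds for all centers, the limit is $\operatorname{sign}(\omega\cdot x)$ with our vector $\omega$. Its values at $\pm e$ give a contradiction.

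\textbf{Step 2.} Fix $\kappa\in(0,1/2)$ such that $f'\le-c<0$ on $I_+=[1-\kappa,1]$ and on $I_-=[-1,-1+\kappa]$. We claim that if $\inf w_t<0$, then there is a point $x$ such that
\begin{equation}\label{bad}
w_t(x)<0,\ \text{ and neither $I_+$ nor $I_-$ contains both $u(x)$ and $u(x+te)$}.
\end{equation}
If not, $Lw_t=f(u(\cdot+te))-f(u)\ge c|w_t|$ wherever $w_t<0$. Translating along a minimizing sequence for $w_t$, we obtain a $C^{1,\alpha}$ function $\tilde w$ with a negative global minimum at $0$ and $L\tilde w(0)>0$. This is impossible.

\textbf{Step 3.} We have $w_t\ge0$ for $t\ge2T_\kappa$. Indeed, suppose that $x$ satisfies \eqref{bad} for such a $t$. By \eqref{far}, neither $u(x)$ nor $u(x+te)$ can belong to $[-1+\kappa,1-\kappa]$. Hence $u(x)>0>u(x+te)$, and $u$ vanishes at some point of the segment joining $x$ to $x+te$. This point is at distance at least $T_\kappa$ from one of the endpoints, which again contradicts \eqref{far}.

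\textbf{Step 4.} Let $t_*=\inf\{t>0:w_{t'}\ge0\text{ for all }t'\ge t\}$, and suppose that $t_*>0$. Then $w_{t_*}\ge0$, and there are $t_j\uparrow t_*$ and points $x_j$ satisfying \eqref{bad} with $t=t_j$. Since $u$ is Lipschitz, both $w_{t_j}(x_j)$ and $w_{t_*}(x_j)$ tend to $0$. By \eqref{bad}, $|u(x_j)|\le1-\kappa/2$ for large $j$.

A subsequence of $u(x_j+\cdot)$ converges to a solution $\tilde u$. The function $\tilde w=\tilde u(\cdot+t_*e)-\tilde u$ is nonnegative and vanishes at $0$. By the equation,
$$0=L\tilde w(0)=-\int\tilde w(y)K(y)\,dy,$$
so that $\tilde w\equiv0$. Therefore $\tilde u(it_*e)=\tilde u(0)\le1-\kappa/2$ for every integer $i$. On the other hand, \eqref{far} with $\kappa/2$ in place of $\kappa$ gives $\tilde u(it_*e)\ge1-\kappa/4$ for large $i$. This contradiction shows that $t_*=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAC} G. Alberti, L. Ambrosio, and X. Cabr\'e, \emph{On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math. 65 (2001).

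\bibitem{ABS} G. Alberti, G. Bouchitt\'e, and P. Seppecher, \emph{Phase transition with the line-tension effect}, Arch. Rational Mech. Anal. 144 (1998).

\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\re^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000).

\bibitem{Be} C. Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. 240 (2025).

\bibitem{BCN} H. Berestycki, L. Caffarelli, and L. Nirenberg, \emph{Monotonicity for elliptic equations in unbounded Lipschitz domains}, Comm. Pure Appl. Math. 50 (1997).

\bibitem{CC1} X. Cabr\'e and E. Cinti, \emph{Energy estimates and 1-D symmetry for nonlinear equations involving the half-Laplacian}, Discrete Contin. Dyn. Syst. 28 (2010).

\bibitem{CC2} X. Cabr\'e and E. Cinti, \emph{Sharp energy estimates for nonlinear fractional diffusion equations}, Calc. Var. Partial Differential Equations 49 (2014).

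\bibitem{CEF} X. Cabr\'e, I. U. Erneta, and J.-C. Felipe-Navarro, \emph{A Weierstrass extremal field theory for the fractional Laplacian}, Adv. Calc. Var. 17 (2024).

\bibitem{CSM} X. Cabr\'e and J. Sol\`a-Morales, \emph{Layer solutions in a half-space for boundary reactions}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{CS} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon, and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{CLL} L. Chen, J. Lan, and H. Liu, \emph{The anisotropic De Giorgi conjecture in $\re^4$}, arXiv:2611.13745.

\bibitem{CSV} E. Cinti, J. Serra, and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019).

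\bibitem{CP} M. Cozzi and T. Passalacqua, \emph{One-dimensional solutions of non-local Allen--Cahn-type equations with rough kernels}, J. Differential Equations 260 (2016).

\bibitem{dPKW} M. del Pino, M. Kowalczyk, and J. Wei, \emph{On De Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. 174 (2011).

\bibitem{DSV} S. Dipierro, J. Serra, and E. Valdinoci, \emph{Improvement of flatness for nonlocal phase transitions}, Amer. J. Math. 142 (2020).

\bibitem{FaS} M. Fazly and Y. Sire, \emph{Symmetry properties for solutions of nonlocal equations involving nonlinear operators}, arXiv:1807.06189.

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Integro-Differential Elliptic Equations}, Birkh\"auser, 2024.

\bibitem{F} A. Figalli, \emph{Regularity of codimension-1 minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. 106 (2017).

\bibitem{FS} A. Figalli and J. Serra, \emph{On stable solutions for boundary reactions: a De Giorgi-type result in dimension $4+1$}, Invent. Math. 219 (2020).

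\bibitem{GM} A. Garroni and S. M\"uller, \emph{A variational model for dislocations in the line tension limit}, Arch. Rational Mech. Anal. 181 (2006).

\bibitem{GG} N. Ghoussoub and C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998).

\bibitem{HRSV} F. Hamel, X. Ros-Oton, Y. Sire, and E. Valdinoci, \emph{A one-dimensional symmetry result for a class of nonlocal semilinear equations in the plane}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017).

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei, and K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\re^3$}, arXiv:2609.21680.

\bibitem{LWWW} H. Lu, S. Wang, J. Wei, and Y. Wu, \emph{Entire monotone solutions of the anisotropic Allen--Cahn equation in dimension 5}, arXiv:2608.30904.

\bibitem{MS} J. H. Michael and L. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\re^n$}, Comm. Pure Appl. Math. 26 (1973).

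\bibitem{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem{S1} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009).

\bibitem{S2} O. Savin, \emph{Rigidity of minimizers in nonlocal phase transitions II}, Anal. Theory Appl. 35 (2019).

\bibitem{SV} O. Savin and E. Valdinoci, \emph{$\Gamma$-convergence for nonlocal phase transitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012).

\bibitem{SSA} R. Schoen, L. Simon, and F. J. Almgren, \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals I, II}, Acta Math. 139 (1977).

\bibitem{Si} L. Simon, \emph{On some extensions of Bernstein's theorem}, Math. Z. 154 (1977).

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

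\bibitem{SZ} P. Sternberg and K. Zumbrun, \emph{A Poincar\'e inequality with applications to volume-constrained area-minimizing surfaces}, J. Reine Angew. Math. 503 (1998).

\end{thebibliography}

\end{document}
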